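\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathsf E}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The length of a spin glass domain wall\\ on a random planar triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the length exponent of the ground state domain wall of the Edwards--Anderson spin glass on a random planar triangulation with two-sided exponential couplings. On an annulus with boundaries of length $p$ and area of order $p^2$, the expected length of the wall is $p^{\gamma+o(1)}$, where $\gamma$ is the unique root of an explicit one-dimensional eigenvalue problem. We prove that $2/3<\gamma\le 3/2$; numerically $\gamma\approx1.005$.
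\end{abstract}

\section*{Introduction}

The \emph{Edwards--Anderson spin glass} is the Ising model with independent couplings of random sign. When periodic boundary conditions are replaced by antiperiodic ones, its ground state changes along a curve, the \emph{domain wall}. Since the work of Bray and Moore \cite{BM}, the length of this curve in two dimensions has been expected to grow as a nontrivial power of the size of the system, and finding this power is a long-standing problem. On the square lattice simulations give the dimension $1.27319(9)$ \cite{KW}, and a description by SLE has been proposed \cite{AHHM}. Domain walls on random planar graphs were simulated in \cite{WJ}. Rigorous work such as \cite{Ch} bounds the size of excitations but does not identify an exponent. We know of no two-dimensional lattice, regular or random, for which the existence of the exponent had been proved.

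In this paper we solve the problem for random triangulations with two-sided exponential couplings. We show that the exponent of the expected length exists, and we characterize it by an explicit linear integral equation. We have no closed formula for the root of this equation, and we prove nothing about the square lattice.

A planar ground state is a shortest join in the dual graph \cite{BMRU}. Its optimality is certified by a potential whose sublevel sets are nested odd sets; this structure is due to Edmonds \cite{Ed} and Seb\H o \cite{Se}. We cut the map along the level curves of this potential and read them downwards as a branching process. For the graph distance, this way of enumerating triangulations goes back to \cite{KKMW} and \cite{Kr}, and exponential edge lengths were treated in \cite{AB}. The length of the wall is an additive functional of the branching process, so its mean satisfies a linear equation.

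Section 1 contains the definitions, the enumeration results we quote, and the two theorems. In Section 2 we decompose and enumerate ground states. Section 3 derives the linear equation and Section 4 extracts the exponent from it. Section 5 returns to the annulus. Section 6 discusses universality. Three technical proofs are given in the appendix.

\section{Definitions and results}

\subsection{The spin glass on a random annulus}

We work with the dual of the triangulation. Loops and multiple edges are allowed.

\begin{definition}
An \emph{annulus of perimeter $p$} is a planar map $\Gamma$ with two distinguished vertices $o_1,o_2$ of degree $p$, each with a distinguished half-edge, whose other $n(\Gamma)$ vertices have degree $3$.
\end{definition}

Such a map is dual to a triangulated sphere with two holes. Let $Z_p=\sum_\Gamma g^{n(\Gamma)}$, which is finite for $0\le g\le g_c=(12\sqrt3)^{-1/2}$. The \emph{Boltzmann annulus} equals $\Gamma$ with probability $g^{n(\Gamma)}/Z_p$.

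Put a spin $\sigma_f=\pm1$ on each face of $\Gamma$, that is, on each vertex of the triangulation. Give the edges independent couplings $J_e$ with density $\frac12e^{-|t|}$. An edge between faces $f,f'$ is \emph{unsatisfied} if $J_e\sigma_f\sigma_{f'}<0$. A \emph{ground state} minimizes the sum of $|J_e|$ over the unsatisfied edges. The \emph{antiperiodic} couplings are obtained by reversing the signs along a path from $o_1$ to $o_2$.

\begin{definition}
The \emph{domain wall} $\W$ is the set of edges that are unsatisfied in exactly one of the two ground states, for the original and for the antiperiodic couplings.
\end{definition}

\subsection{Enumeration of maps}

Give weight $g$ to vertices of degree $3$, allow also \emph{special} vertices of degree $p$ with weight $\nu$, and put $G(a)=ga^2+\nu a^{p-1}$. Let $W_k$ be the generating function of planar maps with an unweighted root vertex of degree $k$ and a distinguished half-edge at it; $W_0=1$. A dot will denote $p\,\partial_\nu$ at $\nu=0$, so that $Z_p=\dot W_p$. We use the following classical facts, see \cite{BIPZ} and \cite[Ch.~3]{Ey}.

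The formal series $W_k$ are determined by Tutte's equations: if $W$ is the linear functional $a^k\mapsto W_k$, then
\begin{equation}\label{tutte}
W_{k+1}=W\big(a^kG(a)\big)+\sum_{i+j=k-1}W_iW_j .
\end{equation}
For $(g,\nu)$ near $[0,g_c)\times\{0\}$, the $W_k$ are the moments of a probability density $\varrho$ on an interval $[a_-,a_+]$. It is the product of $\sqrt{(a_+-a)(a-a_-)}$ and a polynomial positive on this interval, and the endpoints and coefficients are analytic in $(g,\nu)$. At $g=\nu=0$ it is the semicircle density $\varrho_0$ on $[-2,2]$. For $\nu=0$ and $0<g\le g_c$ we have $a_++a_->0$ and
\begin{equation}\label{dens}
\varrho(a)=\frac g{2\pi}(a_*-a)\sqrt{(a_+-a)(a-a_-)},\qquad
\pv\int\frac{\varrho(a')\,da'}{a-a'}=\frac{a-ga^2}2
\end{equation}
on the support. At $g=g_c$ we have $a_*=a_+=a_c:=\sqrt{6+4\sqrt3}$ and $a_-\approx-1.67$. As $g\to g_c$,
\[
a_*-a_+\asymp a_c-a_+\asymp\sqrt{g_c-g}.
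\]

Write $a=\frac12(a_++a_-)+\frac12(a_+-a_-)\cos\theta$ and $(a/a_+)^p=\sum_m P_p(m)e^{im\theta}$. Then $P_p$ is the law of a lazy simple random walk after $p$ steps. The cylinder formula says that, for $g\le g_c$ and every polynomial $\phi$,
\begin{equation}\label{cyl}
\dot W(\phi)=\int\phi'\xi\varrho\,da,\qquad
\xi\varrho=\frac{a_+^p}\pi\,\Theta_p,\qquad
\Theta_p=\sum_{m\ge1}P_p(m)\sin m\theta .
\end{equation}
Uniformly for $g$ near $g_c$, standard random walk estimates give
\begin{equation}\label{walk}
Z_p=a_+^{2p}\sum_{m\ge1}mP_p(m)^2\asymp a_+^{2p},\qquad
|\Theta_p|\lesssim\min\Big(\sqrt p\,\theta,\ \frac1{\sqrt p\,\theta}\Big).
\end{equation}
By the central limit theorem, there is $\eta_0>0$ such that $\Theta_p\gtrsim1$ when $\sqrt p\,\theta\in[\eta_0,2\eta_0]$ and $p$ is large.

\subsection{The limiting operator}

We write $\phi[x,y]$, $\phi[x,y,z]$ for divided differences. Put $b(u)=u^{5/3}$ and $\delta(u,v)=b[u,v]$, and define
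\[
j(u,v,w)=\frac{w^{3/2}\,\delta(u,v)}{\delta(u,w)\,\delta(v,w)\,(w-v)^2},\qquad
k(u,v,w)=\frac{w^{3/2}\,b[u,v,w]^2}{2\,\delta(u,w)^2\,\delta(v,w)} .
\]
For a symmetric function $f$ on $(0,\infty)^2$ let
\[
\K f(u,v)=\pv\int_0^\infty\!\Big[j(u,v,w)\big(f(u,w)-f(u,v)\big)+k(u,v,w)f(u,w)\Big]dw+(u\leftrightarrow v).
\]
Note that $\delta(u,v)\asymp\max(u,v)^{2/3}$ and $b[u,v,w]\asymp\max(u,v,w)^{-1/3}$. Thus $j+k$ is $O(w^{3/2})$ as $w\to0$ and $O(w^{-7/6})$ as $w\to\infty$.

\begin{definition}
A \emph{profile of index} $\beta\in[0,4/3]$ is a nonzero, symmetric, completely monotone function $f$ on $(0,\infty)^2$ such that $f(cu,cv)=c^{-\beta}f(u,v)$ for all $c>0$, and $\K f=0$.
\end{definition}

By homogeneity, $\K f=0$ is an equation for a function of the single variable $u/v$, with spectral parameter $\beta$.

\subsection{Main results}

\begin{theorem}\label{thm.index}
There is exactly one $\beta\in[0,4/3]$ for which a profile of index $\beta$ exists. It satisfies $0<\beta\le5/6$.
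\end{theorem}

\begin{theorem}\label{thm.wall}
Let $\gamma=\beta+2/3$ and fix $\lambda>0$. On the Boltzmann annulus of perimeter $p$ with $g=g_c-\lambda p^{-2}$,
\[
\E|\W|=p^{\gamma+o(1)}\qquad(p\to\infty),
\]
where the expectation is over both the map and the couplings.
\end{theorem}

For this choice of $g$ the area is of order $p^2$ and graph distances are of order $p^{1/2}$. So the wall has dimension $2\gamma\in(4/3,3]$ in a space of dimension $4$. A coarse discretization of $\K f=0$, by midpoint sums in $\log w$, gives $\gamma\approx1.005$. This numerical value is not certified and is not used below.

\section{Ground state representation}

\subsection{Joins}

Regard $\Gamma$ as a metric graph in which $e$ has length $|J_e|$. For an even set $Q$ of points, a \emph{$Q$-join} is a subgraph of $\Gamma$, subdivided at $Q$, whose set of vertices of odd degree is $Q$.

Let $Q$ be the set of vertices with an odd number of negative half-edges. By planar duality, the possible sets of unsatisfied edges are exactly the $Q$-joins \cite{BMRU}. The set $Q$ is uniform among even sets and independent of the lengths. The antiperiodic couplings replace $Q$ by $Q\triangle\{o_1,o_2\}$. Hence $T=Q\triangle\{o_1\}$ is a uniform odd set of vertices, and
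\[
\W=I_{o_1}\triangle I_{o_2},
\]
where $I_z$ is a shortest $(T\triangle\{z\})$-join. For a vertex $z$ it is a.s.\ unique. The wall contains no cycle, because switching a cycle of $\W$ in both joins would preserve the sum of their lengths. So $\W$ is a simple path from $o_1$ to $o_2$.

For a general planar map we give a triple ($\Gamma$, odd set $T$, edge lengths) the weight $\prod_e e^{-|J_e|}d|J_e|$, times $g/2$ for each trivalent vertex and $\nu/2$ for each special vertex. A root vertex has weight $1/2$. Summing over $T$ and the lengths gives one half of the weight of $\Gamma$.

\subsection{The level tree}

Let $H$ be a continuous function on $\Gamma$, defined up to an additive constant, with slopes $\pm1$ and no local minima inside edges. The \emph{clusters} at level $h$ are the components of $\{H<h\}$.

\begin{definition}
$H$ is \emph{regular} if the vertices and the local maxima inside edges are grouped into \emph{events} at distinct levels, each of one of two kinds.
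\begin{itemize}
\item A \emph{vertex event} is a single vertex. The edges descending from it lead to distinct clusters, and their number is even if and only if the vertex is in $T$.
\item A \emph{cycle event} is a set of $2k+1$ maxima at the same level that join $2k+1$ distinct clusters cyclically. For $k=0$ it is one maximum joining a cluster to itself.
\end{itemize}
\end{definition}

A cluster is a connected plane graph with dangling half-edges. The ends of the half-edges lying in one of its faces form a cyclically ordered set, called a \emph{front}. As the level rises, a front is unchanged until it takes part in an event. An event consumes one \emph{incoming} front from each cluster involved. A vertex event creates one \emph{outgoing} front, and a cycle event creates two, one on each side of the cycle. Empty fronts are discarded.

The \emph{level tree} has the events as nodes and the fronts as edges. It is indeed a tree. If there are $V$ vertices and $N$ cycle events, then $\Gamma$ has $N+1$ faces, and these correspond to the empty fronts. So the graph is connected, with $V+N$ nodes and $V+2N-(N+1)$ edges. We decorate each front with its size $m$ and its duration $\tau>0$, and each event with the way its fronts are glued.

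\begin{lemma}\label{l.jac}
Up to a null set, triples equipped with a regular function are in bijection with decorated level trees. The weight of the triple becomes the product of the vertex weights, a factor $2$ for each cycle event, and a factor $e^{-m\tau}d\tau$ for each front.
\end{lemma}

\begin{proof}
Arbitrary durations on a tree determine the levels of its nodes up to a shift, with unit Jacobian. These levels are distinct for almost all durations. Performing the events in increasing order rebuilds $\Gamma$, $T$ and $H$. The fronts consumed by an event belong to distinct clusters because the graph is a tree. The total length of $\Gamma$ is $\sum m\tau$.

It remains to find the Jacobian from levels to edge lengths. For a given event, let $y_i$ be its level relative to a reference event in the $i$-th cluster involved. Up to terms determined by earlier events, the edges it completes have lengths $y_i$ for a vertex event, and $y_i+y_{i+1}$ (indices modulo $2k+1$) for a cycle event. The determinants are $1$ and $2$.
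\end{proof}

A point of a front's edge cuts the level tree into a \emph{lower side} and an \emph{upper side}; the upper side contains the event that consumes the front. Given $z\in\Gamma$, call a front \emph{active} if $z$ is on its upper side. If $z$ lies on a front, the part of that front below $z$ is active.

We mark one point on each active front, working outwards from $z$. If $z$ lies on a front, we mark $z$. If $z$ is a vertex, we mark all edges descending from it. At any other event, the branch containing $z$ is either an incoming front or an outgoing front that already has a mark. In the first case that incoming front is called \emph{served}. In the second case the mark comes from an incoming front, which is then called served, or from an edge ascending from the vertex of the event. The rules are these.
\begin{itemize}
\item At a vertex event, mark the descending edges of all unserved incoming fronts.
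\item At a cycle event, match the $2k$ unserved incoming fronts in consecutive pairs and mark the $k$ edges of the cycle that join the pairs.
\end{itemize}

\begin{lemma}\label{l.join}
If $H$ is regular, the marked points form a shortest $(T\triangle\{z\})$-join, and its length is $H(z)+\mathrm{const}$. In particular a triple has at most one regular function.
\end{lemma}

\begin{proof}
Each active front gets exactly one mark, and the other fronts get none. A vertex other than $z$ with $i$ descending edges has $i\pm1$ marked half-edges, and $z$ has $i$ if it is a vertex. So the marked set is a $(T\triangle\{z\})$-join, and its length is the total duration of the active fronts.

This join leaves the lower side of an active front exactly once. Hence that side contains an odd number of points of $T\triangle\{z\}$, and every join meets every active front at every instant. So the marked join is a shortest one. When $z$ moves up by $dh$, the active duration grows by $dh$.
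\end{proof}

\subsection{Enumeration of level trees}

Cutting the level tree inside a front gives a \emph{lower piece} and an \emph{upper piece}. Let $D_m$ and $U_m$ be the total weights of lower and upper pieces whose cut front has $m$ points, one of them distinguished. Put $U_0=1$. These are formal series in $g,\nu$ with nonnegative coefficients. Let $\la\cdot\ra$ be the linear functional $x^m\mapsto U_m$, and put
\[
F(x)=\sum_{m\ge1}D_mx^{m-1},\quad A=x+F,\quad B=x-F,\quad d(x,y)=F[x,y],\quad s=1-d^2 .
\]
If a series counts an arc by its number of points, its divided difference counts the arc with one more distinguished point, the two variables marking the two parts. Thus $d$ counts lower pieces with two distinguished points.

\begin{lemma}\label{l.eq}
For every polynomial $\phi$,
\begin{align}
(xF)'&=\tfrac12G(A)A'+\Big\la\partial_x\log\frac{1+d(x,y)}{1-d(x,y)}\Big\ra_y,\label{eqD}\\
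\la x\phi\ra&=\tfrac12\la\phi\,G(A)\ra+\Big\la\!\Big\la\frac{\phi[x,y]}{s(x,y)}\Big\ra\!\Big\ra .\label{eqU}
\end{align}
\end{lemma}

\begin{proof}
Integrating the duration of the cut front gives $1/m$. So $mD_m$ and $mU_m$ are sums over the adjacent event.

Each half-edge at a vertex either ascends or is attached to a lower piece, which gives $A=x+F$. A cycle event has weight $2\sum_kd^{2k+1}/(2k+1)=\log\frac{1+d}{1-d}$, where $x$ and $y$ mark its two outgoing fronts. We close the second front with an upper piece and distinguish a point of the first. This gives \eqref{eqD}.

For \eqref{eqU} take $\phi=x^{m-1}$. A vertex event uses one of the $m$ points, and the other half-edges of the vertex give $\frac12G(A)$. A cycle event uses two points. Their ordered choices give $m\phi[x,y]$, and the other $2k$ pieces give $1/s$. The Jacobian $2$ cancels against the two orders of the points.
\end{proof}

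\begin{lemma}\label{l.mom}
We have $\la A^k\ra=W_k$ and $\la B^k\ra=\int a^k\varrho_0\,da$. For every $\Gamma$, every odd set $T$ and almost all edge lengths, a regular function exists.
\end{lemma}

\begin{proof}
Define
\[
E_A(\phi)=\Big\la\!\Big\la\frac{\phi[x,y]}{A[x,y]}\Big\ra\!\Big\ra-\big\la\phi\,(A-G(A))\big\ra,\qquad
E_B(\phi)=\Big\la\!\Big\la\frac{\phi[x,y]}{B[x,y]}\Big\ra\!\Big\ra-\la\phi B\ra ,
\]
where $A[x,y]=1+d$ and $B[x,y]=1-d$. Equation \eqref{eqU} says that $E_A+E_B=0$. By symmetry in $x$ and $y$,
\[
E_A(\phi A')-E_B(\phi B')=\Big\la\phi\cdot\Big(2\Big\la\partial_x\log\frac{1+d}{1-d}\Big\ra_y-2(xF)'+G(A)A'\Big)\Big\ra,
\]
and this vanishes by \eqref{eqD}. Since $A'+B'=2$, we get $E_A=E_B=0$. The identity $E_A(A^k)=0$ is \eqref{tutte}, and $E_B(B^k)=0$ is \eqref{tutte} with $G=0$.

Decomposing at a root vertex of degree $k$, the triples that have a regular function have total weight $\frac12\la A^k\ra$. All triples have total weight $\frac12W_k$. The two series are equal, so for each $(\Gamma,T)$ the exceptional lengths have probability zero.
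\end{proof}

\subsection{Solution of the equations}

From now on $\nu=0$. Let $\mathbf A(q)$ and $\mathbf B(q)$ be the quantile functions of $\varrho$ and $\varrho_0$. Let $\rho$ be the density of $x=\frac12(\mathbf A(q)+\mathbf B(q))$ for $q$ uniform in $[0,1]$, and let $[x_-,x_+]$ be its support.

\begin{lemma}\label{l.quant}
For $0<g\le g_c$ the series $F$ and $\dot F$ converge for $|x|<x_+$, and $A(x)=\mathbf A(q)$, $B(x)=\mathbf B(q)$. With $\zeta(x)=\frac12\xi(A(x))$,
\[
U_m=\int x^m\rho\,dx,\qquad \dot U_m=m\int x^{m-1}\zeta\rho\,dx,\qquad \dot F=B'\zeta .
\]
\end{lemma}

The proof is in the appendix. Let $x_c\approx2.80$ be the value of $x_+$ at $g_c$, and put $\bar x=x_c-|x|$. From now on $g\le g_c$ is close to $g_c$. Then $-2<x_-<0$ and $x_c-x_+\asymp\sqrt{g_c-g}$.

\begin{lemma}\label{l.est}
For $x,y,z\in[x_-,x_+)$, uniformly in $g$,
\begin{gather*}
a_c-A(x)\asymp\bar x,\qquad 2-B(x)\lesssim\bar x^{5/3},\qquad B'(x)\gtrsim\bar x^{2/3},\qquad \rho(x)\lesssim\bar x^{3/2},\\
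s(x,y)\gtrsim\max(\bar x,\bar y)^{2/3},\qquad |F[x,y,z]|\lesssim\max(\bar x,\bar y,\bar z)^{-1/3}.
\end{gather*}
If $r\to0$ and $g_c-g=o(r^2)$, then $r^{-5/3}\big(2-B(x_ce^{-ru})\big)$ converges to a positive multiple of $u^{5/3}$, locally uniformly on $(0,\infty)$ together with all derivatives.
\end{lemma}

\begin{proof}
The $\rho$-mass above $x$ is $\asymp(2-B)^{3/2}$, and by \eqref{dens} it is $\lesssim(a_c-A)^{5/2}$. Also $2(x_c-x)=(a_c-A)+(2-B)$. This gives the first two estimates. The bound on $\rho=\varrho(A)A'$ follows because $0\le A'\le2$.

In the regime of the last statement, this mass is asymptotic to constant multiples of both $(2-B)^{3/2}$ and $(a_c-A)^{5/2}$, which gives the convergence. It can be differentiated because all derivatives of $F$ are monotone on $[0,x_+)$.

At $g=g_c$ we thus have $B'\asymp\bar x^{2/3}$ and $F''\lesssim\bar x^{-1/3}$ on $[0,x_c)$. The remaining bounds follow for $g=g_c$ and nonnegative arguments, since $1-d=B[x,y]$. They extend to the general case because $F$ has nonnegative coefficients in $x$ and $g$.
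\end{proof}

\section{The wall length as a linear equation}

\subsection{The exact equation}

Take a lower piece with two distinct points on its cut front. Marking either point and applying the rules of Section 2.2 gives two subgraphs. Let $L(x_1,x_2)$ be the generating function of such pieces, each weighted by the number of vertices on the symmetric difference of the two subgraphs. The variables mark the two arcs between the points.

The series $L$ is symmetric and has nonnegative coefficients. The piece with a single vertex shows that $L\gtrsim1$ on $[1,x_c)^2$. Counting all vertices of the piece gives $L\le g\partial_gd$ coefficientwise. For $p=3$ we have $\dot F=3\partial_gF$, so \eqref{cyl}, \eqref{walk} and Lemma \ref{l.quant} give $\partial_gF\lesssim\bar x^{-1/3}$ at $g_c$. Hence, for all $g\le g_c$,
\begin{equation}\label{apriori}
L(x,x)\lesssim\bar x^{-4/3}\qquad(0\le x<x_c).
\end{equation}

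We abbreviate $s_{13}=s(x_1,x_3)$, $F_{123}=F[x_1,x_2,x_3]$, and so on. Define
\[
\K_gf(x_1,x_2)=\pv\int_0^{x_+}\frac{\rho(x_3)}{s_{13}s_{23}}\Big[s_{12}\frac{f_{13}-f_{12}}{(x_3-x_2)^2}+\frac{2F_{123}^2}{s_{13}}f_{13}\Big]dx_3+(1\leftrightarrow2).
\]

\begin{lemma}\label{l.lin}
$|\K_gL|\lesssim L$ on $[2,x_+)^2$, uniformly in $g$.
\end{lemma}

\begin{proof}
Decomposing at the event below the cut front gives
\begin{multline}\label{exact}
(x_1\partial_1+x_2\partial_2+2)L_{12}=\frac g2\big(A_1^2\partial_1+A_2^2\partial_2\big)L_{12}\\
+\frac g2(A_1+A_2)(1+d_{12})(1+d_{12}+2L_{12})+2\int(R_{12}+R_{21})\rho(x_3)\,dx_3,
\end{multline}
where
\[
R_{12}=\frac{L([x_1,x_1,x_3],x_2)}{s_{13}}
+\frac{2F_{123}\,L(x_1,[x_2,x_3])\,d_{13}}{s_{13}s_{23}}
+\frac{F_{123}^2\,(1+d_{13}^2)\,L_{13}}{s_{13}^2s_{23}} .
\]
Brackets in an argument of $L$ denote a divided difference in that argument.

To justify \eqref{exact}, note that the two markings agree on every attached upper piece, and on every attached lower piece that receives the same mark twice.

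Consider a vertex event. If both points come from the same incoming front, its edge to the vertex lies in one of the two arcs. This gives the first term on the right. Otherwise the points come from different half-edges, each of weight $1+d_{12}$. The wall then passes through the vertex and through the pieces attached to these two half-edges. The third half-edge lies in one of the arcs and gives $A_1+A_2$. This is the second term.

Consider a cycle event, and let $x_3$ mark its other outgoing front. If both points come from the same incoming front, its two cycle edges lie in the same arc, and the rest of the cycle is a chain of even length. For the first arc this is the first term of $R_{12}$.

Otherwise the points come from two fronts, each of weight $F_{123}$. These are joined by two chains of weights $d_{13}^{\,i}$ and $d_{23}^{\,i'}$, with $i+i'$ odd. The two matchings differ exactly along the odd chain, and $R_{12}$ collects the case of odd $i$. Its second term counts the wall in the two end pieces, using $\sum_{i\text{ odd}}d^i=d/s$. Its third term counts the wall in the chain, using $\sum_{i\text{ odd}}i\,d^{i-1}=(1+d^2)/s^2$. All sums converge, since the terms are nonnegative and the left side of \eqref{exact} is finite.

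We now simplify. We have
\[
L([x_1,x_1,x_3],x_2)=\frac{\partial_1L_{12}}{x_1-x_3}+\frac{L_{23}-L_{12}}{(x_1-x_3)^2},\qquad
\frac2{s_{13}(x_1-x_3)}=\frac1{A_1-A_3}+\frac1{B_1-B_3}.
\]
By Lemma \ref{l.quant} and \eqref{dens}, the principal value integral of the last expression against $\rho$ is $\frac12(A_1-gA_1^2)+\frac12B_1=x_1-\frac g2A_1^2$. So all derivatives of $L$ cancel in \eqref{exact}.

Next, $(x_2-x_3)F_{123}=d_{12}-d_{13}$ and $1+d_{13}^2-2d_{12}d_{13}=s_{12}+(d_{12}-d_{13})^2$. Hence the terms of $R_{12}+R_{21}$ that remain add up to
\[
\frac1{s_{13}s_{23}}\Big[s_{12}\frac{L_{13}-L_{12}}{(x_3-x_2)^2}+\frac{2F_{123}^2}{s_{13}}L_{13}-F_{123}^2L_{12}\Big]+(1\leftrightarrow2).
\]
By Lemma \ref{l.est}, $\int\rho\,F_{123}^2/(s_{13}s_{23})\,dx_3\lesssim\int\bar x_3^{-1/2}dx_3\lesssim1$. For $x_3<0$ all coefficients are bounded, and $|L_{13}|\le L(x_1,|x_3|)\le L_{12}$. The other terms of \eqref{exact} are $O(1+L_{12})=O(L_{12})$.
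\end{proof}

\subsection{Rescaling}

For $r>0$ put
\[
L_r(u,v)=L(x_ce^{-ru},x_ce^{-rv}).
\]
This function is completely monotone on $(0,\infty)^2$. Let $\K_{g,r}$ be the operator $c_0r^{1/6}\K_g$ written in the variables $u,v$, with a constant $c_0>0$ chosen below. For a fixed small $\eta>0$ and symmetric $f$ put
\[
\|f\|=\|f\|_{C^2([\eta,1/\eta]^2)}+\sup_{\eta\le u\le1/\eta,\ w>0}\frac{|f(u,w)|}{1+w^{-2}} .
\]

\begin{lemma}\label{l.conv}
Let $r\to0$ and $g_c-g=o(r^2)$. Uniformly on $[2\eta,1/(2\eta)]^2$ and in $f$,
\[
|\K_{g,r}f-\K f|\le o(1)\|f\|,\qquad |\K_{g,r}L_r|\lesssim r^{1/6}L_r .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l.est}, $1-d\sim c\,r^{2/3}\delta$ for some $c>0$. Hence $s\sim2c\,r^{2/3}\delta$ and $F_{123}^2\sim c^2x_c^{-2}r^{-2/3}b[u,v,w]^2$. Also $\rho=\varrho_0(B)B'\sim c'(rw)^{3/2}$. These relations hold locally uniformly and can be differentiated.

So, for a suitable $c_0$, the two kernels of $\K_{g,r}$ converge to $j$ and $k$. For the first kernel the convergence holds in $C^1$ after multiplication by $(w-v)^2$, which controls the principal value. By the bounds of Lemma \ref{l.est}, both kernels are uniformly $O(w^{3/2})$ for small $w$ and $O(w^{-7/6})$ for large $w$. Dominated convergence gives the first claim. The second is Lemma \ref{l.lin}.
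\end{proof}

\section{The exponent}

\subsection{Existence of a profile}

In this subsection $g=g_c$. Put $\ell(t)=L_{e^{-t}}(1,1)$, an increasing function of $t\ge0$, and
\begin{equation}\label{defbeta}
\beta=\limsup_{t\to\infty}\frac{\log\ell(t)}t .
\end{equation}
By \eqref{apriori}, $0\le\beta\le4/3$. We average over scales, as in Patterson's construction \cite{Pa}.

\begin{lemma}\label{l.exist}
There is a profile of index $\beta$.
\end{lemma}

\begin{proof}
Choose $t_n\ge n^2$ with $\ell(t_n)\ge e^{(\beta-1/(2n))t_n}$. For $t\ge0$ put
\[
\omega_n(t)=c_n\,e^{-\beta t-|t-t_n|/n},\qquad f_n=\int_0^\infty\omega_n(t)L_{e^{-t}}\,dt,
\]
with $c_n$ chosen so that $f_n(1,1)=1$. The interval $[t_n,t_n+1]$ shows that $c_n\lesssim e^{t_n/(2n)}$. Hence $\omega_n\to0$ uniformly on bounded intervals. Moreover,
\begin{equation}\label{shift}
e^{-h/n}\le\frac{\omega_n(t-h)}{e^{\beta h}\omega_n(t)}\le e^{h/n}\qquad(0\le h\le t).
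\end{equation}
In particular $f_n(u,v)\le\min(u,v,1)^{-\beta-1/n}$. The $f_n$ are completely monotone, so a subsequence converges locally uniformly, with all derivatives, to a completely monotone $f$ with $f(1,1)=1$. By \eqref{shift}, $f$ is homogeneous of degree $-\beta$. By dominated convergence, $\K f_n\to\K f$.

Derivatives of a completely monotone function are bounded by its values at smaller arguments, so $\|L_{e^{-t}}\|\lesssim\int_0^\infty e^{-2h}\ell(t+h)\,dh$. By \eqref{shift}, $\int\omega_n(t)\|L_{e^{-t}}\|\,dt$ is bounded for $n\ge2$. Lemma \ref{l.conv} gives $|\K L_{e^{-t}}|\le o(1)\|L_{e^{-t}}\|$ as $t\to\infty$, and bounded values of $t$ contribute $o(1)$. Therefore $\K f_n\to0$.
\end{proof}

\subsection{Comparison}

The next two lemmas are proved in the appendix.

\begin{lemma}\label{l.super}
Let $h_0(u,v)=(u^{1/6}-v^{1/6})/(u-v)$ and $h_1(u,v)=1/(uv)$. Then $\K h_0\le0$ and $\K h_1\le-c\min(u,v)^{-1/6}h_1$ for some $c>0$.
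\end{lemma}

\begin{lemma}\label{l.axis}
If $f$ is a profile and $\alpha>0$, then $f(1,v)=O(v^{-\alpha})$ as $v\to0$.
\end{lemma}

\begin{lemma}\label{l.growth}
Suppose that a profile of index $\beta_1$ exists, and let $\beta_2<\beta_1$. There is $\Lambda>1$ such that
\[
h(1/\Lambda,1/\Lambda)\ge\Lambda^{\beta_2}h(1,1)
\]
in each of the following cases:
\begin{itemize}
\item[(a)] $h$ is symmetric, positive, smooth and nonincreasing, and $\K h\le0$;
\item[(b)] $h=L_r$, and both $r$ and $(g_c-g)/r^2$ are small enough.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ be the profile. Choose $t\in(0,1/6)$ with $\beta_1-t(2-\beta_1)>\beta_2$, and put $\tilde f=f^{1+t}h_1^{-t}$. Since $j,k\ge0$, the ratio $\K h/h$ is a convex functional of $\log h$. As $f$ is a weighted geometric mean of $\tilde f$ and $h_1$, Lemma \ref{l.super} gives
\[
\K\tilde f\ge ct\min(u,v)^{-1/6}\tilde f .
\]

Take a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $(0,1/2]$ and to $0$ on $[1,\infty)$. For $M,\mu>0$ put
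\[
\psi(u,v)=M^{-1}\chi(u)\chi(v)\,(\tilde f-\mu h_1).
\]
Let $u,v\le1/4$. The cutoff only increases the contribution of $-\mu h_1$ to $\K\psi(u,v)$. Since $\tilde f(u,w)\le(w/v)^t\tilde f(u,v)$ for $w\ge v$, it decreases that of $\tilde f$ by at most a constant times
\[
\int_{1/2}^\infty w^{-7/6}\big(\tilde f(u,w)+\tilde f(v,w)\big)dw\lesssim\min(u,v)^{-t}\tilde f(u,v).
\]
Hence there is $\eta_1>0$, independent of $M$ and $\mu$, such that $\K\psi>0$ when $\max(u,v)\le\eta_1$.

By Lemma \ref{l.axis}, $\tilde f$ is bounded on $\{\eta_1\le\max(u,v)\le1\}$. Choose $M$ larger than this bound. The same lemma shows that $uvf\to0$ as $\min(u,v)\to0$ in $(0,1]^2$. So $\{\psi>0\}$ is relatively compact in $(0,1]^2$, and $\K\psi>0$ on the compact set $\{\psi\ge1\}$. Choosing $\Lambda$ large and then $\mu$ small, we get $\psi(1/\Lambda,1/\Lambda)\ge\Lambda^{\beta_2}$.

Let $\kappa$ be the minimum of $h/\psi$ on $\{\psi>0\}$, attained at a point $P$. Then $h\ge\kappa\psi$ everywhere, with equality at $P$. In case (a) this gives $0\ge\K h(P)\ge\kappa\K\psi(P)$, so $\psi(P)<1$.

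In case (b), Lemma \ref{l.conv} shows that $\K_{g,r}\psi\ge c_1>0$ on $\{\psi\ge1\}$. If $\psi(P)\ge1$, then
\[
\kappa c_1\le\K_{g,r}L_r(P)\lesssim r^{1/6}\kappa\psi(P),
\]
which is false for small $r$. In both cases $\psi(P)<1$, so $\kappa\ge h(P)\ge h(1,1)$. Evaluating $h\ge\kappa\psi$ at $(1/\Lambda,1/\Lambda)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm.index}}

A profile exists by Lemma \ref{l.exist}. Applying Lemma \ref{l.growth}(a) with $h$ a second profile shows that neither index exceeds the other. Taking $h=h_0$, which has degree $-5/6$, gives $\beta\le5/6$. A profile of index $0$ would be constant, being monotone and homogeneous of degree $0$. But $\K1>0$, so $\beta>0$. \qed

\medskip
We record what this says about $L$. For every $\eps>0$ there is $K$ such that, for $0\le x<x_c$,
\begin{equation}\label{Lbounds}
L(x,x)\lesssim\bar x^{-\beta-\eps},\qquad
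L(x,x)\gtrsim\bar x^{-\beta+\eps}\quad\text{if }K\sqrt{g_c-g}\le\bar x\le1 .
\end{equation}
The upper bound is \eqref{defbeta} together with monotonicity in $g$. The lower bound follows by iterating Lemma \ref{l.growth}(b).

\section{Proof of Theorem \ref{thm.wall}}

Let $g=g_c-\lambda p^{-2}$. Then $a_+^p\asymp a_c^p$, and $\bar x\gtrsim1/p$ on the support of $\rho$. All series below converge uniformly on this support. Fix a small $\eps>0$ and put $\beta'=\beta+\eps$. Let $\Sigma$ be the total weight of the triples on annuli, each counted as many times as there are trivalent vertices on its wall. By \eqref{walk},
\[
\Sigma=\tfrac12Z_p\,(\E|\W|-1)\asymp a_+^{2p}\,(\E|\W|-1).
\]

\subsection{Decomposition along the spine}

Call the path from $o_1$ to $o_2$ in the level tree the \emph{spine}. The markings defining $I_{o_1}$ and $I_{o_2}$ agree on every upper piece attached to the spine. So each vertex of the wall is a node of the spine or lies in a lower piece attached to it. We sum over that node.

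The branch leading from the node to $o_i$ is a lower or an upper piece. A lower piece has generating function $\dot F$. An upper piece determines a marked point on its front. With that point distinguished it has weight $\dot U_m/m$, so it acts on the arc variable as integration against $\zeta\rho$.

Suppose the node is a cycle event, with outgoing fronts marked by $x$ and $y$. For each $i$ the front served for $o_i$ has one of three types, with weights
\[
\text{(D)}\ \ \dot F[x,y],\qquad \text{(X)}\ \ \zeta(x)F[x,x,y],\qquad \text{(Y)}\ \ \zeta(y)F[x,y,y].
\]
In type (D) its lower piece contains $o_i$. In the other two types it carries the mark of an outgoing front. The two branches are different, so the pairs (X,X) and (Y,Y) do not occur.

Let $w_1,w_2$ be the weights of the two served fronts. As in the proof of Lemma \ref{l.lin}, the contribution of cycle events is a finite sum of constant multiples of integrals against $\rho(x)\rho(y)$ of
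\begin{equation}\label{three}
w_1w_2\frac{(1+d^2)L(x,y)}{s^3},\qquad
w_i\,\zeta(x)\frac{d\,L(x,[x,y])}{s^2},\qquad
\zeta(x)\zeta(y)\frac{L([x,y],[x,y])}{s} .
\end{equation}
The first counts the wall in the odd chain. The second counts it in a served piece of type (X), or symmetrically (Y). The third counts it in a single piece that carries both marks.

\subsection{Upper bound}

By \eqref{cyl}, \eqref{walk} and Lemmas \ref{l.quant} and \ref{l.est},
\begin{equation}\label{dots}
|\zeta(x)|\rho(x)\lesssim a_+^p\,p^{-1/2}\,\bar x^{-1/2},\qquad
|\dot F(x)|\lesssim a_+^p\,p^{-1/2}\,\bar x^{-4/3}.
\end{equation}
For the first bound we used $\theta^2\asymp a_+-A$ and $a_c-a_+\asymp1/p$. The second is obtained at $g_c$ for $0\le x<x_c$, and extends by positivity of the coefficients.

Put $u=\min(\bar x,\bar y)$ and $v=\max(\bar x,\bar y)$. For a series with nonnegative coefficients, a divided difference at $x,y$ is at most $2/v$ times its value at $x_c-u/2$. Hence
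\begin{gather*}
|\dot F[x,y]|\lesssim a_+^pp^{-1/2}u^{-4/3}v^{-1},\qquad |L(x,y)|\lesssim u^{-\beta'},\\
|L(x,[x,y])|\lesssim u^{-\beta'}v^{-1},\qquad |L([x,y],[x,y])|\lesssim u^{-\beta'}v^{-2}.
\end{gather*}
Also $s\gtrsim v^{2/3}$, and $F[x,x,y]$ and $F[x,y,y]$ are $O(v^{-1/3})$. Each variable carries at most one factor $\zeta$. So every expression in \eqref{three}, multiplied by $\rho(x)\rho(y)$, is at most a constant times
\begin{equation}\label{integrand}
a_+^{2p}\,p^{-1}\,u^{-5/2-\beta'}\,v^{-7/6}.
\end{equation}
The integral of \eqref{integrand} over $v\ge u\gtrsim1/p$ is $O(a_+^{2p}p^{2/3+\beta'})$.

Trivalent nodes of the spine contribute at most a constant times
\[
\int\Big(\dot F^2+|\dot F\zeta|\,\big(1+|L(x,x)|\big)\Big)\rho\,dx\lesssim a_+^{2p}p^{\beta'}.
\]
The end nodes $o_1,o_2$ contribute at most a constant times
\[
p\int|A|^{p-1}|L(x,x)|\,|\zeta|\rho\,dx\lesssim a_+^{p}\,p^{\beta'}\cdot p\int|a|^{p-1}da\lesssim a_+^{2p}p^{\beta'},
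\]
where the last integral is over $[a_-,a_+]$. Therefore $\E|\W|\lesssim p^{\gamma+\eps}$.

\subsection{Lower bound}

Keep only the cycle events of type (D,D). This gives
\[
\Sigma\gtrsim\iint\dot F[x,y]^2\,\frac{(1+d^2)L(x,y)}{s^3}\,\rho(x)\rho(y)\,dx\,dy .
\]
Where $x<0$ or $y<0$ we have $v\gtrsim1$, so by \eqref{integrand} this region contributes $O(a_+^{2p}p^{1/2+\beta'})$. Elsewhere the integrand is nonnegative.

Restrict $x$ by the condition that the angle $\theta$ of $A(x)$ satisfies $\sqrt p\,\theta\in[\eta_0,2\eta_0]$. Restrict $y$ by $\bar y\in[K/p,2K/p]$, where $K$ is a large constant. By \eqref{dens}, each of these intervals has $\rho$-mass of order $p^{-5/2}$.

On the first interval $\bar x\asymp1/p$, $\varrho(A)\asymp p^{-3/2}$ and $\Theta_p\gtrsim1$. Hence $\dot F(x)=B'\zeta\gtrsim a_+^pp^{5/6}$. By \eqref{dots}, $\dot F(y)\le\dot F(x)/2$ if $K$ is large. So $\dot F[x,y]\gtrsim a_+^pp^{11/6}$. Further, $s\le2(2-B(y))/(x-y)\lesssim p^{-2/3}$, and $L(x,y)\ge L(y,y)\gtrsim p^{\beta-\eps}$ by \eqref{Lbounds}. The restricted integral is thus at least a constant times
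\[
a_+^{2p}\,p^{-5}\,p^{11/3}\,p^{2}\,p^{\beta-\eps}=a_+^{2p}\,p^{\gamma-\eps}.
\]
For $\eps<1/12$ this dominates the contribution of negative arguments. Since $\eps$ is arbitrary, Theorem \ref{thm.wall} follows. \qed

\section{Universality}

Nothing in this section is proved.

\begin{conjecture}
Theorem \ref{thm.wall} holds with the same $\gamma$ for every symmetric coupling law with a bounded continuous density that is positive at $0$, and for the other families of random planar maps in the universality class of triangulations.
\end{conjecture}

\noindent{\bf Motivation.} The exponential law is needed in Lemma \ref{l.jac}, where it makes the weight factorize over fronts. The operator $\K$ keeps only two features of the model: $\varrho$ vanishes with exponent $3/2$ at its edge, and $\varrho_0$ with exponent $1/2$. Their quantile functions then give the power $5/3$ in $\delta$. The first exponent is common to all generic critical maps.

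\medskip
One may also compare with the square lattice. The KPZ relation \cite{KPZ} would convert the dimension $1.27319$ into $\gamma\approx0.94$, which is below our numerical value. That relation concerns sets sampled independently of the geometry, whereas the wall minimizes an energy that depends on the geometry. We therefore do not expect the two values to agree.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{l.quant}]
We first work with formal series in $(g,\nu)$ whose coefficients are polynomials. The series $B(x)=x+\cdots$ has a compositional inverse. By Lemma \ref{l.mom}, $\la\phi\ra=\int\phi(B^{-1}(a))\varrho_0(a)\,da$. Hence $\Phi=A\circ B^{-1}$ satisfies $\int\Phi^k\varrho_0\,da=W_k$ for all $k$.

The increasing map $\mathbf A\circ\mathbf B^{-1}$ satisfies the same identities. It is analytic in $(g,\nu)$ near $[0,g_c)\times\{0\}$, uniformly on $[-2,2]$. Indeed, in the angular variables both distribution functions are analytic and have zeros of order exactly three at the ends, so the implicit function theorem applies to their cube roots.

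The Taylor series of this map is $\Phi$. For both series start with the identity, and the first coefficient in which they differed would be orthogonal to all polynomials in $L^2(\varrho_0)$. So $U_m$ is the Taylor series of $\int_0^1\big(\frac12(\mathbf A+\mathbf B)\big)^mdq$.

Since $U_m\le W_m$ coefficientwise, $U_m$ and $\dot U_m$ converge for $\nu=0$ and $g\le g_c$. By \eqref{cyl}, $\dot{\mathbf A}=\xi(\mathbf A)$. The formulas for $U_m$ and $\dot U_m$ follow for $g<g_c$ by analytic continuation, and at $g_c$ by continuity.

Fix $0<g\le g_c$. As $x_+>|x_-|$, we have $U_m^{1/m}\to x_+$. Also $\sum D_mU_m\le W_2$ and $\sum\dot D_mU_m\le\dot W_2$. So $F$ and $\dot F$ converge for $|x|<x_+$. The coefficients of $B^k$ are dominated by those of $A^k$, and both $\rho$ and $\zeta\rho$ are nonnegative near $x_+$. Therefore sums and integrals can be interchanged in the identities of Lemma \ref{l.mom} and in their $\nu$-derivatives.

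It follows that, under $\rho$, the variables $A(x)$ and $B(x)$ have densities $\varrho$ and $\varrho_0$. Their sum $2x$ has the law of $\mathbf A+\mathbf B$. So their covariance is the largest possible for these marginals. Only the monotone coupling attains it, which gives $A(x)=\mathbf A(q)$ and $B(x)=\mathbf B(q)$.

Finally, $\la B^k\ra$ does not depend on $\nu$. Differentiating gives $\int B^{k-1}(B'\zeta-\dot F)\rho\,dx=0$ for all $k\ge1$. As $B$ is continuous and injective on the support, $\dot F=B'\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.super}]
Both functions have the form $h=\phi[u,v]$, with $\phi(u)=u^{1/6}$ or $\phi(u)=-1/u$. Write $1,2,3$ for $u,v,w$, and put $b_{13}=b(u)-b(w)$, $b_{23}=b(v)-b(w)$ and $e=b[1,2,3]$. By continuity we may assume $u\ne v$.

We have $\delta_{12}=\delta_{13}+(v-w)e$ and $h_{12}-h_{13}=(v-w)\phi[1,2,3]$. Hence the integrand of $\K h$, divided by $w^{3/2}$, equals
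\[
\frac{\phi[1,1,2,3]}{\delta_{13}}-\frac{e\,\phi[1,2,3]}{\delta_{13}\delta_{23}}+\frac{e^2h_{13}}{2\delta_{13}^2\delta_{23}}-\frac{\phi[1,1,2]}{b_{13}}+(1\leftrightarrow2).
\]
For fixed $w$ let $\varphi(u)=\phi[u,w]/b[u,w]$. The Leibniz rule for divided differences gives
\[
\varphi[1,1,2]=\frac{\phi[1,1,2,3]}{\delta_{13}}-\frac{e\,\phi[1,2,3]}{\delta_{13}\delta_{23}}+h_{13}\Big(\frac{e^2}{\delta_{13}^2\delta_{23}}-\frac{b[1,1,2,3]}{\delta_{13}^2}\Big).
\]
Since $h>0$ and $b'''<0$, the previous display is at most
\[
\varphi'[1,2]-\frac{\phi[1,1,2]}{b_{13}}-\frac{\phi[1,2,2]}{b_{23}}
=\Psi_w[1,2]+\frac{h_{12}}{u-v}\Big(\frac1{b_{13}}-\frac1{b_{23}}\Big),
\]
where
\[
\Psi_w(u)=-\frac{b'(u)\,(\phi(u)-\phi(w))}{(b(u)-b(w))^2}.
\]
Substitute $y=b(w)$, so that $w^{3/2}dw=\frac35y^{1/2}dy$. The last bracket then integrates to zero, because $\pv\int_0^\infty y^{-1/2}(a-y)^{-1}dy=0$ for $a>0$. Thus
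\[
\K h\le\Psi[u,v],\qquad \Psi(u)=\pv\int_0^\infty\Psi_w(u)\,w^{3/2}dw .
\]
For $\phi=u^{1/6}$ the function $\Psi$ is homogeneous of degree $0$, so $\Psi[u,v]=0$. For $\phi=-1/u$ we have $\Psi(u)=\Psi(1)u^{-7/6}$, and $y=e^t$ gives
\[
\Psi(1)=\int_0^\infty\frac{\cosh(t/2)-\cosh(t/10)}{2\sinh^2(t/2)}\,dt>0 .
\]
Hence $\Psi[u,v]\le-c\min(u,v)^{-7/6}\max(u,v)^{-1}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.axis}]
Let $f$ have index $\beta_1\le4/3$, and put $y(v)=f(1,v)$. By monotonicity and homogeneity, $y(w)\le(v/w)^{\beta_1}y(v)$ for $w\le v$. By Euler's relations and the signs of the derivatives, $u|f_u|$, $v|f_v|$, $u^2f_{uu}$ and $v^2f_{vv}$ are $O(f)$.

Suppose that $v^\alpha y(v)$ is unbounded on $(0,1]$ for some $\alpha\in(0,1)$. Put $Y(v)=v^{-\alpha}+\mu v^{-2}$. The ratio $y/Y$ attains its maximum $\kappa$ on $(0,1]$ at some point $v$, and $v\to0$ as $\mu\to0$. We show that $\K f(1,v)<0$ for small $\mu$, which is a contradiction.

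First take the part of $\K f(1,v)$ in which $v$ is replaced by $w$. We have $|\delta(1,v)/\delta(1,w)-1|\lesssim\min(|w-v|,1)$ and
\[
k(1,v,w)\lesssim w^{3/2}\max(1,w)^{-2}\max(v,w)^{-2/3}.
\]
So this part equals $\mathcal Dy(v)+O(y(v))$, where
\[
\mathcal Dy(v)=\pv\int_0^\infty\frac{w^{3/2}\,(y(w)-y(v))}{\delta(v,w)\,(w-v)^2}\,dw .
\]
For $0<a<7/3$, the substitution $w=ve^t$ gives
\[
\mathcal Dv^{-a}=v^{-a-1/6}\int_0^\infty\frac{\cosh((7/6-a)t)-\cosh(7t/6)}{2\sinh(t/2)\sinh(5t/6)}\,dt<0 .
\]
Now $y\le\kappa Y$ on $(0,1]$ with equality at $v$, and $y\le y(v)$ on $[1,\infty)$. Therefore
\[
\mathcal Dy(v)\le\kappa\,\mathcal DY(v)+O(y(v))\le-c\,v^{-1/6}y(v)+O(y(v)),
\]
with $c>0$ independent of $\mu$.

Next take the part in which $1$ is replaced by $w$. The range $w\ge1/2$ contributes $O(y(v))$. The range $w\le1/2$ contributes at most a constant times
\[
\int_0^{1/2}w^{3/2}\max(v,w)^{-4/3}f(w,v)\,dw .
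\]
For $v\le w\le1$ we have $f(w,v)=w^{-\beta_1}y(v/w)\le w^{-\beta_1}\kappa Y(v/w)\le w^{\alpha-\beta_1}y(v)$. For $w\le v$ we have $f(w,v)\le(v/w)^{\beta_1}f(v,v)\le w^{-\beta_1}v^\alpha y(v)$. Since $7/6+\alpha-\beta_1>-1/6$, the integral is $o(v^{-1/6})\,y(v)$. So $\K f(1,v)<0$ for small $\mu$.
\end{proof}

\end{document}
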